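# Mirror descent is optimal in every normed space

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that, for every feasible set and every norm, the deterministic oracle complexity of Lipschitz convex minimization is at least the sequential fat-shattering dimension, up to subpolynomial factors in the number of queries and the accuracy. Consequently, on the unit ball of any infinite-dimensional Banach space, the optimal complexity exponent equals the uniform convexity index of the space, and no deterministic method has a better exponent than mirror descent. This refutes Sridharan's conjecture that the ordinary fat-shattering dimension governs oracle complexity. It also determines the optimal exponent for Hölder-smooth minimization in all correspondingly smooth spaces.

## 1. Introduction

Following Bach [1], Peña [2] analyzes generalized mirror descent and conditional subgradient methods in arbitrary geometry. His rates depend only on a curvature exponent, which for mirror descent is determined by the regularizer. We ask whether mirror descent with the best regularizer is the best possible method, or whether some geometry admits a faster one.

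### Setting

Let $X$ be a real normed space with unit ball $\mathbb B$ and dual ball $\mathbb B^*$, and let $K\subseteq\mathbb B$. A deterministic method minimizes a convex 1-Lipschitz function $f:X\to\mathbb R$ over $K$. It queries points $x_1,x_2,\dots$ anywhere in $X$, and its output counts as its last query. Let $N(K,\varepsilon)$ be the least number of first-order queries that guarantees error below $\varepsilon$. Logarithms are to base 2, and $\operatorname{aco}$ denotes the absolutely convex hull, with $\operatorname{aco}\emptyset=\{0\}$.

A **tree** of depth $D$ and margin $\alpha$ in a set $S$ consists of:

- a functional $g_u\in\mathbb B^*$ and a number $b_u$ for each sign string $u$ of length less than $D$;
- a nonempty **leaf** $S_\omega\subseteq S$ for each $\omega\in\{\pm1\}^D$, such that

$$\omega_i\big(g_{\omega_{<i}}(x)-b_{\omega_{<i}}\big)\ge\alpha\qquad(x\in S_\omega,\ 1\le i\le D).$$

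The **sequential fat-shattering dimension** $\operatorname{sfat}(S,\alpha)$ is the supremum of such depths [3]. The ordinary dimension $\operatorname{fat}(S,\alpha)$ requires $(g_u,b_u)$ to depend only on the length of $u$.

### Previous results

- Nemirovski and Yudin [4] proved that mirror descent is optimal for high-dimensional $\ell_p$ balls.
- Srebro, Sridharan and Tewari [5] proved that it is nearly optimal for *online regret* in general symmetric geometries. There the adversary may change the function in every round.
- For one fixed function, the best general lower bound I know is $\operatorname{fat}$, due to Srebro and Sridharan [6]. Sridharan [7, §10.1.2, Question 3] proposed that $\operatorname{fat}$ determines the complexity in general.
- Bullins, Guzmán, Martínez-Rubio and Molina [8] recently proved general *upper* bounds in terms of $\operatorname{sfat}$. They settled the $\ell_p/\ell_q$ case, where the two dimensions nearly coincide.

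In general the gap between the two dimensions is unbounded. We prove the missing lower bound.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Suppose $\operatorname{sfat}(K,\varepsilon)\ge d$ for an integer $d\ge1$, and put
$$H=C\,2^{(\log(d/\varepsilon))^{0.9}}.$$
For every deterministic method and every $1\le T\le d/H$, there are a convex 1-Lipschitz $f$ and a point $x^*\in K$ such that
$$f(x_t)\ge f(x^*)+\varepsilon/H\qquad(t=1,\dots,T).$$
This holds even if each query reveals $f$ on the whole ball of radius $\varepsilon/(HT)$ around it. In particular, $N(K,\varepsilon/H)>d/H$.

For a Banach space $X$, let $q(X)$ be the infimum of all $q\ge2$ such that some equivalent norm has modulus of convexity of power type $q$. Put $q(X)=\infty$ if there is none.

**Theorem 2.**

(a) Let $K$ be a closed, convex, symmetric subset of the unit ball of a Banach space, and let $r\ge2$. If $N(K,\varepsilon)=O(\varepsilon^{-r})$, then for every $r'>r$, mirror descent with a suitable regularizer needs only $O(\varepsilon^{-r'})$ queries.

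(b) For every infinite-dimensional Banach space,
$$\limsup_{\varepsilon\to0}\frac{\log N(\mathbb B,\varepsilon)}{\log(1/\varepsilon)}=q(X).$$

(c) There is a Banach space with $\operatorname{fat}(\mathbb B,\varepsilon)=O(\varepsilon^{-2})$ for which $N(\mathbb B,\varepsilon)$ has no polynomial bound.

**Theorem 3.** Let $1<p\le2$, and let $X$ be an infinite-dimensional Banach space with an equivalent $p$-uniformly smooth norm. Consider minimizing over $\mathbb B$ the convex functions whose Bregman distance satisfies $D_f(y,x)\le\|y-x\|^p$. The supremum of the exponents $\beta$ for which a deterministic first-order method has error $O(T^{-\beta})$ is
$$p-1+p/q(X).$$

For comparison, the conditional gradient exponent in [2] for this class is $p-1$.

Theorem 1 does not involve the dimension, so it applies uniformly to families of finite-dimensional problems. Randomized methods, and the removal of the factor $H$, are not treated here.

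### Plan of the proof

A tree gives the adversary a long sequence of cuts. The difficulty is to make them tangents of a single convex function.

Section 3 extracts many small trees whose functionals take nearly only two values on certain earlier "centers". In Section 4 the adversary spends one small tree per query and answers with the largest consistent value. If this value were ever small, duality would give a Markov chain on the earlier queries. Section 5 shows that most steps of such a chain have only a low-rank effect on its future. Section 6 shows that this contradicts the branching of the small trees.

## 2. Parameters

Put $\Lambda=\lceil\log(d/\varepsilon)\rceil$. We have $\varepsilon\le1$ and $d\ge H\ge C$, so we may assume that $\Lambda$ exceeds any absolute constant. Set
$$B=\lceil2^{\Lambda^{1/3}}\rceil,\quad Q=\lceil2^{\Lambda^{2/3}}\rceil,\quad U=2^{\Lambda^{0.7}},\quad W=2^{\Lambda^{0.85}},$$
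$$m=\lceil W^3\rceil,\quad P=10\Lambda B,\quad\rho=2^{-20\Lambda Q}.$$
Each term in the list $\Lambda,B,Q,U,W,H$ exceeds any fixed power of the preceding term. In particular, $d\ge H\ge W^7$.

Take a tree of depth $d$ and margin $\varepsilon$ in $K$, and let $S$ contain one point from each leaf. Since $|S|=2^d$, every tree in $S$ has depth at most $d$.

Let $i\ge0$ be the first index with
$$\operatorname{sfat}(S,\varepsilon W^{i+1})\le U^{-2}\operatorname{sfat}(S,\varepsilon W^i).$$
Put $\varepsilon_1=\varepsilon W^i$ and $d_1=\operatorname{sfat}(S,\varepsilon_1)$. Then $d_1\ge dU^{-2i}>0$, so $\varepsilon_1\le1$ and $i\le\Lambda^{0.15}$. Hence $d_1\ge d/W^2$. With $\kappa=\min\{W\varepsilon_1,2\}$ and $\gamma=\varepsilon_1/U$, we have
$$\operatorname{sfat}(S,\kappa)\le d_1/U^2,\qquad1\le\kappa/\gamma\le WU,\qquad\kappa\ge2^{-\Lambda}.\tag{1}$$

Let $l_0=\lceil\Lambda^{1/3}\rceil$, and let $j_0$ be the largest integer with $mP^{j_0+l_0+1}\le d_1$. Then $0\le j_0\le\Lambda^{2/3}$. Put $M=B^{j_0}\le2^\Lambda$. Both $4^{j_0+l_0}$ and $(10\Lambda)^{j_0}P^{l_0+2}$ are at most $U$. Therefore
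$$\gamma\le\varepsilon_14^{-j_0-l_0},\qquad M\ge\frac{d_1}{mU}\ge2T.\tag{2}$$

## 3. Building flat trees

A **weighted tree** of depth $D$ is a tree with a probability measure giving each leaf mass $2^{-D}$.

**Lemma 4.** Take a weighted tree in $S$ with depth $D$, margin $\alpha$ and measure $\mu$. If $\mu(A)\ge2^{1-D}$, then for some node $(g,b)$, both sets $A\cap\{\pm(g-b)\ge\alpha\}$ have measure at least $\mu(A)/(2d)$.

*Proof.* Descend from the root, always taking the child that carries more of $A$. The final leaf carries at most half of $A$. So one of the $D\le d$ discarded children carries at least $\mu(A)/(2d)$, and so does its sibling. ∎

### The game

Two players, Builder and Pruner, play at most $M$ rounds. The position is a set $A$, initially $S$. In each round:

1. Builder may *register* up to $\Lambda$ finite families $\mathcal F\subseteq\mathbb B^*$. Builder then presents a weighted tree of depth $m$ in $A$.
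2. Pruner may declare a *center* $c\in\mathbb B$. Pruner then replaces $A$ by a subset of presented measure at least $2^{-3m}$.

Fix a registered family $\mathcal F$ and $g\in\mathcal F$. Divide the centers declared since the registration into **runs**: a new run starts when $g$ differs by more than $4\kappa$ from its value at the first center of the current run. Pruner must ensure that
$$\text{the number of runs is at most }1+\frac{\log|\mathcal F|+3\Lambda}{10\Lambda Q}.\tag{3}$$

A presented tree is **flat** if there is $c^*\in\mathbb B$ with the following property. For each previously declared center $c$, there is $c'\in\{0,c^*\}$ such that $|g(c-c')|\le5\kappa$ for all functionals $g$ of the tree.

**Lemma 5.** Builder can play $M$ rounds presenting only flat trees of margin $\gamma$.

*Proof.* We prove the following for $0\le j\le j_0$ and $0\le l\le l_0$, by induction on $j+l$.

> **Claim $(j,l)$.** Suppose the position contains a weighted tree of depth $D=mP^{j+l+1}$, margin $\alpha$ and measure $\mu$. Suppose its functionals lie in a family $\mathcal F\subseteq\mathbb B^*$ with $\log|\mathcal F|\le6\Lambda Q^l$. Then Builder can play the next $B^j$ rounds so that:
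> - each presented tree has margin $\alpha4^{-j-l}$ and functionals in $\operatorname{aco}\mathcal F$;
> - each is flat with respect to the centers declared during these rounds;
> - the final position has $\mu(A)\ge2^{-D}$.

The lemma follows from Claim $(j_0,l_0)$ and (2). Indeed, a tree in $S$ has fewer than $2^d$ functionals, and $d\le Q^{l_0}$. The recursion below registers at most $j_0+l_0+1\le\Lambda$ families per round.

Whenever we build a new tree from $\mu$, we weight it by the average $\mu'$ of the measures $\mu(\cdot\mid\text{leaf})$. If all its leaves have $\mu$-measure at least $a$, then $\mu\ge a\mu'$.

**Base case: $j=0$ or $l=0$.** Register $\mathcal F$. In each round, apply Lemma 4 recursively to build a tree of depth $m$ in $A$ whose leaves have measure at least $2^{-2\Lambda m}\mu(A)$. Present this tree.

A round retains at least a $2^{-5\Lambda m}$ fraction of $\mu(A)$. Since $5\Lambda mB^j\le D/2$, all sets involved have measure at least $2^{-D/2}$, so Lemma 4 remains applicable.

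If $j=0$, flatness is vacuous. If $l=0$, then (3) allows only one run, and we take $c^*$ to be the first center.

**Inductive step: $j,l\ge1$.** Put $D'=D/P$.

*Case 1.* The position contains a tree of depth $D'$ and margin $\alpha/4$ whose leaves have $\mu$-measure at least $2^{-D/2}$, and whose functionals lie in some $\mathcal F'\subseteq\mathcal F$ with $\log|\mathcal F'|\le6\Lambda Q^{l-1}$.

Apply Claim $(j,l-1)$ to this tree. At the end, $\mu(A)\ge2^{-D/2-D'}\ge2^{-D}$.

*Case 2.* There is no such tree.

Register $\mathcal F$ and play $B$ blocks of $B^{j-1}$ rounds. Each block will retain at least a $2^{-5\Lambda D'}$ fraction of $\mu(A)$. Since $5\Lambda BD'=D/2$, all sets constructed below have measure at least $2^{-D/2}$.

At the start of a block, describe each $g\in\mathcal F$ by listing, for each of its runs, the starting round and the integer $\lfloor g(c)/\kappa\rfloor$ at the first center $c$. By (3) there are at most $2Q^{l-1}$ runs. Each entry has fewer than $2^{3\Lambda}$ possible values. So there are at most $2^{6\Lambda Q^{l-1}}$ descriptions.

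Choose one representative in $\mathcal F$ for each description, and let $\hat g$ be the representative of $g$. Then $|g(c)-\hat g(c)|\le9\kappa$ at every center of the earlier blocks. Thus $\tilde g=(g-\hat g)/2$ satisfies
$$|\tilde g(c)|\le5\kappa\quad\text{at all these centers.}\tag{4}$$

We now build a two-colored tree of depth $2D'$ in $A$. To split a set, apply Lemma 4 to obtain $g$ and two parts $A_\pm$. Let $\lambda_\pm$ be medians of $\hat g$ on $A_\pm$.

- If $\lambda_+-\lambda_-\ge\alpha$, keep $A_+\cap\{\hat g\ge\lambda_+\}$ and $A_-\cap\{\hat g\le\lambda_-\}$. Then $\hat g$ separates them with margin at least $\alpha/4$. Color the node red.
- Otherwise, keep $A_+\cap\{\hat g\le\lambda_+\}$ and $A_-\cap\{\hat g\ge\lambda_-\}$. The values of $g-\hat g$ on these sets differ by at least $\alpha$, so $\tilde g$ separates them with margin $\alpha/4$. Color the node blue.

Each child keeps a fraction at least $1/(4d)\ge2^{-2\Lambda}$ of its parent.

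A two-colored complete binary tree of depth $a+b$ contains a red subtree of depth $a$ or a blue subtree of depth $b$, where subtrees may skip levels. This follows by induction: if the root is red, apply the statement for $(a-1,b)$ to both children, and argue symmetrically if it is blue.

A red subtree of depth $D'$ would put us in Case 1. So there is a blue one, with leaves of measure at least $2^{-4\Lambda D'}\mu(A)$. Play the block by applying Claim $(j-1,l)$ to it, with the family $\{\tilde g:g\in\mathcal F\}$. This family lies in $\operatorname{aco}\mathcal F$ and has at most $|\mathcal F|$ members.

The block retains a fraction at least $2^{-4\Lambda D'-D'}$, as required. Flatness holds for centers of the current block by induction. It holds for centers of earlier blocks by (4), with $c'=0$. ∎

## 4. The adversary

Builder follows Lemma 5. The adversary plays Pruner, as follows, until it has answered $T$ queries.

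### Step 1: concentrate

Start with $\nu$ equal to the presented measure. Suppose some $g\in\mathbb B^*$ and $b$ satisfy
$$\nu\{g\ge b+\kappa\}\ge\rho\quad\text{and}\quad\nu\{g\le b-\kappa\}\ge\rho.$$
One of these two parts of $\operatorname{supp}\nu$ has smaller $\operatorname{sfat}(\cdot,\kappa)$ than $\operatorname{supp}\nu$, since otherwise their trees could be joined into a deeper one. (This is Littlestone's argument [9].) Condition $\nu$ on that part, and repeat.

If this happens $\lfloor m/(60\Lambda Q)\rfloor$ times, call the round *void*. Set $A=\operatorname{supp}\nu$, declare no center, and answer no query. Whether or not the round is void, the conditioning event has presented measure at least $2^{-m/3}$.

Positions only shrink. So by (1) and (2), the number of void rounds is at most
$$\frac{120\Lambda Q\,d_1}{mU^2}\le\frac M2.$$
At least $T$ non-void rounds are therefore available.

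In the $t$-th non-void round, declare the mean $c_t$ of $\nu$ as the center. Each $g\in\mathbb B^*$ takes values in an interval of length $2\kappa$, except on a set of $\nu$-mass at most $2\rho$. Its mean is within $4\rho\le\kappa$ of that interval. Hence
$$\nu\{x:|g(x-c_t)|>3\kappa\}\le2\rho\qquad(g\in\mathbb B^*).\tag{5}$$

### Step 2: enforce the run bound

Give each registered pair $(\mathcal F,g)$ the weight
$$|\mathcal F|^{-1}2^{10\Lambda Q(\text{number of runs}-1)},$$
and let $\Phi_t$ be the total weight just after $c_t$ is declared.

Delete each point $x$ for which the pairs with $|g(x-c_t)|>3\kappa$ have total weight above $8\rho\Phi_t$. By (5) and Markov's inequality, this removes $\nu$-mass at most $1/4$. Next delete each leaf whose remaining mass is below $2^{-m-2}$. This removes at most another $1/4$.

Let $\nu_t\le2\nu$ be $\nu$ conditioned on what remains. Then
$$\nu_t(S_\omega)\le2^{-m/2},\qquad\nu_t\{x:|g(x-c_t)|>3\kappa\}\le4\rho\quad(g\in\mathbb B^*).\tag{6}$$

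We check by induction that $\Phi_t\le2^{3\Lambda}$, which implies (3). For $r<t$, the center $c_t$ is an average of points that survived the deletion at $c_r$. By convexity, using the weights at time $r$,
$$\sum_{(\mathcal F,g)}\text{weight}\cdot\big(|g(c_t-c_r)|-3\kappa\big)_+\le16\rho\Phi_r.$$
A pair's weight is constant during a run. So the pairs whose run began at $c_r$ and is broken by $c_t$ have total weight at most $16\rho\Phi_r/\kappa$. Broken runs therefore add at most
$$2^{10\Lambda Q}\cdot M\cdot16\rho\,2^{3\Lambda}/\kappa\le1$$
to the total weight at time $t$. Each registration adds 1. Thus $\Phi_t\le(\Lambda+1)M\le2^{3\Lambda}$.

### Step 3: answer the query

Put $\eta=\gamma/(40U)$. Let $\bar x_t=x_t$ if $\|x_t\|\le4$, and $\bar x_t=0$ otherwise. For each surviving leaf $\omega$, let $y_t^\omega$ be the mean of $\nu_t$ conditioned on that leaf.

Choose a surviving leaf $\omega$ and an affine 1-Lipschitz function $a$ to maximize $a(\bar x_t)$ subject to
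$$a(y_t^\omega)\le0,\qquad a(\bar x_r)\le h_r\quad(r<t).\tag{7}$$
The maximum is attained by weak* compactness. Call the maximizing function $a_t$, and put $h_t=a_t(\bar x_t)$.

The new position consists of the points of $\operatorname{supp}\nu_t$ in the chosen leaf with $a_t(x)\le\eta/2$. On that leaf, $a_t(x)-a_t(y_t^\omega)$ has mean zero and is at least $-2$. So we keep at least an $\eta/5$ fraction of the leaf. The new position has presented measure at least
$$2^{-m/3}\,2^{-m-2}\,\eta/5\ge2^{-3m},$$
and the move is legal.

Answer the query according to the convex 1-Lipschitz function
$$f_t(x)=\frac12\max\Big\{2\|x\|-2,\ \max_{r\le t}\Big(a_r(x)-\frac{r\eta}{4T}\Big)\Big\}.$$

**Proposition 6.** For all $t\le T$, we have $h_t\ge\eta$.

*Proof of Theorem 1 from Proposition 6.* Take $f=f_T$. We claim that $f=f_t$ within distance $\eta/(8T)$ of $x_t$.

If $\|x_t\|\le4$, this follows from the offsets $r\eta/(4T)$ and from $a_r(x_t)\le h_t=a_t(x_t)$ for $r>t$. If $\|x_t\|>4$, it follows from $a_r(x)\le\|x\|+1\le2\|x\|-2$ for $\|x\|\ge3$. So all answers are consistent with $f$.

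Any $x^*$ in the final position has $f(x^*)\le\eta/4$, while $f(x_t)\ge3\eta/8$ for all $t$. Finally, $\eta/8\ge\varepsilon/(320U^2)\ge\varepsilon/H$. ∎

## 5. Two probabilistic lemmas

### Most steps of a small Markov chain have low-rank influence

The next lemma was suggested by finite-dimensionality theorems for harmonic functions [10, 11]. Its proof does not use them.

Let $Z_0,\dots,Z_T$ be a Markov chain with $T<2^\Lambda$ and at most $2^{2\Lambda}$ states. Assume each state can occur at only one time. At state $s$, the chain draws a label $\omega$ from a finite distribution depending on $s$. It then draws the next state from a distribution depending on $(s,\omega)$.

Let $p(s)$ be the probability of visiting $s$, and discard states with $p(s)=0$. Let $\Gamma(s,z)$ be the probability of visiting $z$ strictly later, given $s$. Let $\Gamma(s,\omega,z)$ be the same probability given also the label at $s$.

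**Lemma 7.** One can write $\Gamma(s,\omega,z)=L_s(\omega,z)+R_s(\omega,z)$ so that each matrix $L_s$ has rank at most $U$, both terms vanish when $\Gamma(s,z)=0$, and for every $z$,
$$\sum_sp(s)\,\mathbb E_\omega|R_s(\omega,z)|\le U\,p(z)+2^{-5\Lambda}.$$

*Proof.* For each $j\ge0$, take the least multiple of $2^j$ exceeding $i$. Those of these numbers that are at most $T$ are the *checkpoints* of time $i$. There are at most $\Lambda$ of them, and they include $i+1$ when $i<T$.

For $\Gamma(s,z)>0$, let $\tau(s,z)$ be the power of two in $[2\Gamma(s,z),4\Gamma(s,z))$.

Given a path and times $i<k$, an *$i$-backstep* from $k$ moves to the last checkpoint $\ell<k$ of $i$ such that
$$\Gamma(Z_\ell,Z_k)\le\tau(Z_i,Z_k).$$
It *fails* if there is no such checkpoint. Put $J=\lceil\sqrt\Lambda\rceil$.

**Successful backsteps give low rank.** Fix a state $s$ at time $i$. Let $b,b'$ range over the states reachable from $s$ at checkpoints of $i$. Put $\pi(b)=\Gamma(s,b)$, so that $\sum_b\pi(b)\le\Lambda$.

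For $z$ reachable from $s$, let $F(b,z)$ be the probability, starting from $b$, that the chain visits $z$ and that the $i$-backstep from $z$ lands on $b$. With $s$ fixed, this event depends only on the path from $b$ to $z$. It is impossible unless $\Gamma(b,z)\le\tau(s,z)$. Hence
$$F(b,z)\le\min\{1,4\Gamma(s,z)\}.$$

Given $(s,\omega)$, consider the probability that $z$ is visited and that $J+1$ successive $i$-backsteps from it succeed. By the Markov property, it equals
$$\sum_{b_0,\dots,b_J}\Gamma(s,\omega,b_0)F(b_0,b_1)\cdots F(b_J,z)=u_\omega^{\mathsf T}G^Jw_z,$$
where
$$u_\omega(b)=\frac{\Gamma(s,\omega,b)}{\sqrt{\pi(b)}},\qquad G(b,b')=\sqrt{\frac{\pi(b)}{\pi(b')}}\,F(b,b'),\qquad w_z(b)=\sqrt{\pi(b)}\,F(b,z).$$

Since $0\le\Gamma(s,\omega,b)\le1$ has mean $\pi(b)$, we have $\mathbb E_\omega\|u_\omega\|_2^2\le2^{2\Lambda}$. Also $\|w_z\|_2^2\le\Lambda$. Moreover $0\le G(b,b')\le4\sqrt{\pi(b)\pi(b')}$, so $G$ has Frobenius norm at most $4\Lambda$.

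Remove the largest $\lfloor U/J\rfloor$ singular values of $G$, and call the remainder $\Delta$. Then $\|\Delta\|_{\rm op}\le U^{-1/3}$. By telescoping, $G^J-\Delta^J$ has rank at most $U$. Define
$$L_s(\omega,z)=u_\omega^{\mathsf T}(G^J-\Delta^J)w_z$$
for $z$ reachable from $s$, and $L_s(\omega,z)=0$ otherwise.

For reachable $z$, the remainder $R_s(\omega,z)$ is the sum of two terms. The first is $u_\omega^{\mathsf T}\Delta^Jw_z$. As $\sum_sp(s)\le2^\Lambda$, it contributes at most
$$2^{2\Lambda}\sqrt\Lambda\,U^{-J/3}\le2^{-6\Lambda}$$
to the sum in the lemma. The second is the probability that $z$ is visited and a backstep fails. It contributes
$$\mathbb E\big[\mathbf 1\{z\text{ visited}\}\cdot\#\{i:\text{one of the }J+1\text{ successive }i\text{-backsteps from }z\text{ fails}\}\big].\tag{8}$$

**Few starting times fail.** For fixed $z$, the process $\Gamma(Z_a,z)$ is a nonnegative martingale before the time of $z$. Call $\sigma$ a *$(z,\tau)$-crossing* if it is the first time this process exceeds $\tau$ after some time at which it was at most $\tau/2$. By the maximal inequality, the probability of at least $n$ such crossings is at most $2^{-n}$.

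Call a path *tame* if:

- $\Gamma(Z_i,Z_k)\ge2^{-10\Lambda}$ for all $i<k$;
- for each $z$ and each power of two $\tau\in[2^{-10\Lambda},4]$, there are at most $10\Lambda$ crossings.

By union bounds, each condition fails with probability at most $2^{-7\Lambda}$. So paths that are not tame contribute at most $2\cdot2^{-6\Lambda}$ to (8).

Fix a tame path and a time $k$. Let $\Sigma_k$ consist of $k$ and all $(Z_k,\tau)$-crossings for the above values of $\tau$. Then $|\Sigma_k|=O(\Lambda^2)$.

For $i<k$, let $\sigma$ be the first time in $(i,k)$ with $\Gamma(Z_\sigma,Z_k)>\tau(Z_i,Z_k)$. Put $\sigma=k$ if there is none. Then $\sigma\in\Sigma_k$, and every checkpoint in $(i,\sigma)$ is eligible for the backstep. There are three possibilities.

1. The backstep fails. Then $i=\sigma-1$.
2. It lands at $\ell\ge\sigma$. For some $j$, $\ell$ is the least multiple of $2^j$ exceeding $i$. So it is also the first multiple of $2^j$ at or after $\sigma$.
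3. It lands at $\ell<\sigma$. Then $\ell$ is the last checkpoint before $\sigma$. Let $2^j$ be the largest power of two dividing $\ell$. The least multiple of $2^{j+1}$ exceeding $i$ is $\ell+2^j$, so $\ell+2^j\ge\sigma$. Thus $\ell$ is the last multiple of $2^j$ before $\sigma$.

Consequently, as $i$ varies, a backstep from $k$ has only $O(\Lambda^3)$ possible landing times, and it fails for only $O(\Lambda^2)$ values of $i$. Iterating, the count in (8) is at most $(O(\Lambda^3))^{J+1}\le U$ on a tame path. Tame paths therefore contribute at most $Up(z)$. Adding the three contributions proves the lemma. ∎

### Leaves avoid low-dimensional and flat directions

**Lemma 8.** Take a tree of depth $m$ and margin $\gamma$ in $\mathbb B$. Let $\omega$ be a random leaf, with all probabilities at most $2^{-m/2}$, and let $y^\omega\in\operatorname{conv}S_\omega$.

Let $Y$ be a subspace of dimension at most $U+2$. Let $\mathcal V$ be a set of at most $2^\Lambda$ vectors of norm at most 8, with $|g(v)|\le8\kappa$ for every $v\in\mathcal V$ and every functional $g$ of the tree. Then
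$$\Pr\big[y^\omega\in Y+10U\operatorname{aco}\mathcal V+\tfrac\gamma4\mathbb B\big]\le2^{-3\Lambda}.$$

*Proof.* In any such representation, the component in $Y$ has norm at most $82U$. Take a $\gamma/4$-net $\mathcal N$ of that ball of $Y$, of size at most $(1+656U/\gamma)^{U+2}\le2^{3\Lambda U}$.

Write $(g_i,b_i)$ for the node at $\omega_{<i}$. On the event in question, some $a\in\mathcal N$ and $v\in10U\operatorname{aco}\mathcal V$ satisfy
$$\omega_i\big(g_i(a)-b_i+g_i(v)\big)\ge\gamma/2\qquad\text{for all }i.$$
Let $\xi_i(a)$ be $g_i(a)-b_i$ clipped to $[-81U\kappa,81U\kappa]$. Since $|g_i(v)|\le80U\kappa$, the inequality remains true with $\xi_i(a)$ in place of $g_i(a)-b_i$.

Put $\zeta_i=\omega_i-\mathbb E[\omega_i\mid\omega_{<i}]$. Then $\zeta_i=|\zeta_i|\omega_i$, so
$$\sum_i\zeta_i\xi_i(a)+\sum_i\zeta_ig_i(v)\ge\frac\gamma2\sum_i|\zeta_i|.\tag{9}$$

Predict each $\omega_i$ by its conditionally more likely value, breaking ties in a fixed way. Each mistake has $|\zeta_i|\ge1$. The set of mistakes determines $\omega$, and fewer than $2^{0.3m}$ sets have size below $m/20$. So $\sum_i|\zeta_i|\ge m/20$, except with probability at most $2^{-m/5}$.

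Outside that exception, one of the two sums on the left of (9) is at least $\gamma m/80$. For the second sum, linearity lets us take $v\in\pm10U\mathcal V$. This leaves at most $2^{3\Lambda U}+2^{\Lambda+1}$ fixed martingales, each with increments $O(U\kappa)$.

By Azuma's inequality and (1), each reaches $\gamma m/80$ with probability at most
$$\exp\big(-cm\gamma^2/(U\kappa)^2\big)\le\exp(-cW/U^4),$$
where $c>0$ is absolute. A union bound completes the proof. ∎

## 6. Proof of Proposition 6

Suppose that $h_t<\eta$.

**The dual Markov chain.** Fix $r\le t$ and a surviving leaf $\omega$ of the $r$-th non-void round. By the minimax theorem, the maximum of $a(\bar x_r)$ under the constraints (7) for this round and leaf equals
$$\min_\theta\Big\{\sum_{k=1}^{r-1}\theta_kh_k+\Big\|\bar x_r-\theta_0y_r^\omega-\sum_{k=1}^{r-1}\theta_k\bar x_k\Big\|\Big\},$$
where $\theta=(\theta_0,\dots,\theta_{r-1})$ ranges over probability vectors. This value is at most $h_r$. So there are $\theta$ and $e$, depending on $(r,\omega)$, with
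$$\bar x_r=\theta_0y_r^\omega+\sum_{k=1}^{r-1}\theta_k\bar x_k+e,\qquad\sum_{k=1}^{r-1}\theta_kh_k+\|e\|\le h_r,\qquad\|e\|\le8.\tag{10}$$

Define a chain that starts at index $t$. At an index $r\ge1$, it draws a leaf $\omega$ according to $\nu_r$, then moves to index $k$ with probability $\theta_k$. Index 0 is absorbing and is reached by time $T$. Taking pairs (time, index) as states, we can apply Lemma 7.

For a state $z$ with index $r\ge1$, put
$$\alpha_z=\mathbb E_\omega\theta_0,\qquad\beta_z=\mathbb E_\omega\|e\|,\qquad v_z=\mathbb E_\omega[\theta_0y_r^\omega+e].$$
All sums over states below omit those with index 0. Absorption happens exactly once. Together with the second relation in (10), iterated, this gives
$$\sum_zp(z)\alpha_z=1,\qquad\sum_zp(z)\beta_z\le h_t<\eta.\tag{11}$$
Iterating the first relation gives, for each state $s$ with index $r$ and each label $\omega$,
$$\bar x_r=\theta_0y_r^\omega+e+\sum_z\Gamma(s,\omega,z)v_z.\tag{12}$$

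For a state $z$ with index $k$, (6) implies $\|\mathbb E_\omega[\theta_0(y_k^\omega-c_k)]\|\le3\kappa\alpha_z+8\rho$. We can therefore write
$$v_z=\alpha_zu_k+v_z',\qquad\|u_k-c_k\|\le3\kappa,\qquad\|v_z'\|\le\beta_z+8\rho,\tag{13}$$
where $u_k$ depends only on $k$.

**Absorption usually happens at a cheap pair.** Put $\phi_z=\alpha_z+(\beta_z+8\rho)/\eta$. Then $\phi_z\le2^{2\Lambda}$, and $\sum_zp(z)\phi_z\le3$ by (11). Define
$$\operatorname{cost}(s,\omega)=\|e\|/\eta+\sum_z|R_s(\omega,z)|\,\phi_z.$$
Lemma 7 and (11) give
$$\sum_sp(s)\,\mathbb E_\omega\operatorname{cost}(s,\omega)\le1+3U+2^{-\Lambda}\le5U.$$

Call $(s,\omega)$ *cheap* if $\theta_0>0$ and $\operatorname{cost}(s,\omega)\le10U\theta_0$. The probability of absorption from $(s,\omega)$ is $p(s)\Pr(\omega\mid s)\theta_0$. So the chain is absorbed from a cheap pair with probability at least $1/2$.

**Cheap pairs are rare.** Fix a state $s$ with index $r$. The tree of that round is flat; let $c^*$ be its witness. For $k<r$, choose $c_k'\in\{0,c^*\}$ as in the definition of flatness. Put
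$$\mathcal V=\{u_k-c_k':1\le k<r\}.$$
These vectors have norm at most $2+3\kappa\le8$. Every functional of the tree is at most $8\kappa$ in absolute value on them.

Let $Y$ be the span of $\bar x_r$, $c^*$ and the vectors $\sum_zL_s(\omega,z)v_z$ for all $\omega$. Then $\dim Y\le U+2$.

Suppose $(s,\omega)$ is cheap. In (12), write $\Gamma=L_s+R_s$, apply (13) to the terms involving $R_s$, and divide by $\theta_0$. Only states with index below $r$ occur. The coefficients of the vectors in $\mathcal V$ have absolute sum at most $10U$. The error terms have total norm at most $10U\eta=\gamma/4$. Hence
$$y_r^\omega\in Y+10U\operatorname{aco}\mathcal V+\tfrac\gamma4\mathbb B.$$

By (6) and Lemma 8, the labels with this property have probability at most $2^{-3\Lambda}$ given $s$. So the chain is absorbed from a cheap pair with probability at most $\sum_sp(s)2^{-3\Lambda}\le2^{-2\Lambda}$. This contradicts the lower bound $1/2$.

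Proposition 6, and with it Theorem 1, is proved. ∎

## 7. Proofs of Theorems 2 and 3

We use the following published results. Let $K$ be as in Theorem 2(a), and put
$$\mathcal R_n=\sup\ \mathbb E\sup_{x\in K}\frac1n\sum_{i=1}^n\omega_ig_{\omega_{<i}}(x).$$
Here the signs are independent and uniform, and the outer supremum is over all choices of $g_u\in\mathbb B^*$.

**(A) Chaining** [3].
$$\mathcal R_n\le\inf_{0<\alpha\le1}\Big\{4\alpha+\frac{12}{\sqrt n}\int_\alpha^1\sqrt{\operatorname{sfat}(K,\beta/2)\ln(2en/\beta)}\,d\beta\Big\}.$$

**(B) Online universality** [5, Theorem 4 and Lemmas 2, 5, 7]. Suppose $\mathcal R_n=O(n^{-1/r})$ with $r\ge2$. Then for each $r'>r$ there is an $r'$-uniformly convex regularizer bounded on $K$. Mirror descent with any such regularizer has error $O(n^{-1/r'})$. If $K=\mathbb B$, then $X^*$ also has martingale type $r'/(r'-1)$.

**(C) Renorming** [12]. For $2\le q<\infty$, the dual $X^*$ has martingale type $q/(q-1)$ if and only if $X$ has an equivalent norm with modulus of convexity of power type $q$.

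### Proof of Theorem 2

(a) For each $\delta>0$, we have $H\le C_\delta(d/\varepsilon)^\delta$. If $N(K,\varepsilon)=O(\varepsilon^{-r})$, Theorem 1 shows that every tree of margin $\varepsilon$ has depth $d=O(H^{1+r}\varepsilon^{-r})$. Taking $\delta$ small gives
$$\operatorname{sfat}(K,\varepsilon)=O(\varepsilon^{-r_1})\qquad\text{for every }r_1>r.\tag{14}$$
Then (A), with $\alpha=n^{-1/r_1}$, gives $\mathcal R_n=O(n^{-1/r_1}\sqrt{\log n})$. Now apply (B).

(b) For each $q>q(X)$, mirror descent with the $q$-th power of a suitable equivalent norm gives $N(\mathbb B,\varepsilon)=O(\varepsilon^{-q})$. Conversely, for every $0<r<q(X)$,
$$\operatorname{sfat}(\mathbb B,\varepsilon)\ge\varepsilon^{-r}\quad\text{for arbitrarily small }\varepsilon.\tag{15}$$
For $r<2$, this follows from Dvoretzky's theorem and Hahn–Banach, which give $\operatorname{fat}(\mathbb B,\varepsilon)\ge c\varepsilon^{-2}$. For $r\ge2$, failure of (15) would give $q(X)\le r$ by (A), (B) and (C). The derivation of (14) is valid for every $r>0$, so (15) gives the lower bound.

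(c) James [13] constructed a nonreflexive space $E$ of Rademacher type 2. Take $X=E^*$. By local reflexivity, $X^*=E^{**}$ has type 2. If $g_1,\dots,g_n$ witness $\operatorname{fat}(\mathbb B,\varepsilon)\ge n$, then
$$n\varepsilon\le\mathbb E\Big\|\sum_i\omega_ig_i\Big\|=O(\sqrt n).$$
So $\operatorname{fat}(\mathbb B,\varepsilon)=O(\varepsilon^{-2})$. But $X$ is not reflexive, so it has no equivalent uniformly convex norm. Thus $q(X)=\infty$, and (b) applies. ∎

### Proof of Theorem 3

With a $q$-uniformly convex regularizer, the accelerated method for Hölder-smooth functions has error $O(T^{-(p-1+p/q)})$ [14, 15]. This applies for every $q>q(X)$.

For the converse we use local smoothing, following Guzmán and Nemirovski [16]. Fix $0<r<q(X)$ and take $\varepsilon$ as in (15). Apply Theorem 1 with $d=\lceil\varepsilon^{-r}\rceil$ and $T=\lfloor d/H\rfloor=\varepsilon^{-r+o(1)}$. Put $\sigma=\varepsilon/(2HT)$.

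Choose an equivalent norm $|\cdot|\ge\|\cdot\|$ such that
$$|y+w|^p+|y-w|^p\le2|y|^p+C_1\|w\|^p.$$
For a convex 1-Lipschitz $f$, define the convex function
$$f^\sigma(x)=\inf_y\{f(x+y)+\sigma^{1-p}|y|^p\}.$$
Only points with $\|y\|\le\sigma$ matter in this infimum, and $f-\sigma\le f^\sigma\le f$. Moreover,
$$f^\sigma(x+w)+f^\sigma(x-w)-2f^\sigma(x)\le C_1\sigma^{1-p}\|w\|^p.$$
So $\sigma^{p-1}f^\sigma/C_1$ belongs to the class in the theorem.

Its value and gradient at $x$ are determined by $f$ within distance $2\sigma$ of $x$. The oracle of Theorem 1 can therefore simulate any first-order method for this class. For some $f$, that method has error at least
$$\frac{\sigma^{p-1}}{C_1}\cdot\frac{\varepsilon}{2H}=T^{-(p-1+p/r)+o(1)}.$$
This holds for arbitrarily large $T$. Letting $r\uparrow q(X)$ completes the proof. ∎
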